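\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\La}{\Lambda}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cT}{\mathcal T}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\fn}{\mathfrak n}
\newcommand{\res}{\mathsf r}
\newcommand{\ns}{\sideset{}{^\circ}\sum}

\title[Kinetic limit for exact solutions]{Stochastic model for wave turbulence: kinetic limit for exact solutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the cubic NLS equation on a large torus with weak damping and a weak random force, scaled so that the damping, the force and the nonlinear transfer of energy act on the same time scale. In dimension $d\ge3$ we prove that the energy spectrum of the exact solution converges to the solution of the damped/driven wave kinetic equation. The amplitude parameter is small but fixed. The period and the time interval may be as large as a stretched exponential of the inverse viscosity. For every $d\ge2$ we find the limit of each term of the formal series for the spectrum, which solves a problem of Dymov and Kuksin.
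\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The setting}
Wave turbulence predicts that the distribution of energy among the modes of a weakly nonlinear wave system in a large box obeys a kinetic equation. We prove this for the exact solutions of a stochastic model.
\smallskip

\noindent{\it Zakharov--L'vov setting.}
We take the model of \cite{ZL} in the form used by Dymov and Kuksin \cite{DK1}:
\begin{equation}\label{nls}
\dot u+i\nu^{-1}\Delta u+\mathfrak Au=i\rho\,(|u|^2-2\|u\|^2)u+\dot\eta,\qquad u(-T)=0 .
\end{equation}
Here $x\in\R^d/L\Z^d$, $d\ge2$, $0<\nu\le1/2$, $0<T\le\infty$, $\Delta=(2\pi)^{-2}\sum\partial_j^2$, and $\|u\|^2$ is the mean value of $|u|^2$. The dot is the derivative in the slow time $\tau$. The damping $\mathfrak A$ and the force $\dot\eta$ are diagonal in the Fourier basis. For $u=L^{-d/2}\sum v_se^{2\pi is\cdot x}$, $s\in\Z^d_L=L^{-1}\Z^d$, the equation is
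\begin{equation}\label{veq}
\begin{gathered}
\dot v_s-i\nu^{-1}|s|^2v_s+\ga_sv_s=i\rho\,\cY_s(v,v,v)+b(s)\dot\beta_s,\\
\cY_s(v^1,v^2,v^3)=L^{-d}\sum_{s_1+s_2=s_3+s}(1-\delta^{s_1}_{s_3}-\delta^{s_2}_{s_3})\,v^1_{s_1}v^2_{s_2}\bar v^3_{s_3}.
\end{gathered}
\end{equation}
The $\beta_s$ are independent standard complex Wiener processes, $d\beta_s\,d\bar\beta_s=2d\tau$, and $b$ is a real Schwartz function. The function $\ga$ is smooth on $\R^d$ and, for some $r_*\ge0$,
\begin{equation}\label{gamma}
\ga_s\ge1,\qquad C^{-1}\lan s\ran^{2r_*}\le\ga_s\le C\lan s\ran^{2r_*},\qquad|\partial^\alpha\ga_s|\le C_\alpha\ga_s\quad\forall\alpha .
\end{equation}
The main example is $\mathfrak A=(1-\Delta)^{r_*}$.\footnote{In \cite{DK1} the function $\ga$ is radial, and its derivatives of order higher than three are only required to grow polynomially.} We fix $\varkappa>0$ and always assume that
\begin{equation}\label{scaling}
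\rho=\sqrt{\eps/\nu},\qquad L\ge\nu^{-1-\varkappa}.
\end{equation}
In the fast time $t=\tau/\nu$ the nonlinearity has strength $\sqrt{\eps\nu}$, so the kinetic time corresponds to $\tau\sim1/\eps$. The scaling is called critical if $\eps$ stays fixed as $\nu\to0$.

The energy spectrum is $\mathcal N_s(\tau)=\EE|v_s(\tau)|^2$. It should be compared with the solution of the wave kinetic equation (WKE)
\begin{equation}\label{wke}
\dot m=-2\ga m+\eps K(m)+2b^2,\qquad m(-T)=0,
\end{equation}
where
$$
K(m)(s)=2\pi\int_{\R^d}\frac{dx}{|x|}\int_{x^\perp}(m_1m_2m_3+m_1m_2m_s-m_1m_3m_s-m_2m_3m_s)\,dy
$$
and $m_1=m(s+x)$, $m_2=m(s+y)$, $m_3=m(s+x+y)$. Let $|f|_r=\sup_s\lan s\ran^r|f(s)|$. By \cite[Lemma~4.2]{DK1}, for $r>d$ the four trilinear operators which form $K$ are bounded in this norm. So for small complex $\eps$ the Duhamel form of \eqref{wke} is a contraction in a ball of the norm $\sup_\tau|\cdot|_r$. Its solution is analytic in $\eps$:
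$$
m=\sum_{j\ge0}\eps^jm^j,\qquad|m^j(\tau)|_r\le C_r^{j+1}.
$$
For $T=\infty$ this solution is the steady state.

Let $v=\sum\rho^nv^{(n)}$ be the formal solution of \eqref{veq}. The formal series for the spectrum is $\sum\rho^k\fn^k_s$, where
$$
\fn^k_s=\sum_{k_1+k_2=k}\EE v_s^{(k_1)}\bar v_s^{(k_2)} .
$$
The process $A^M=\sum_{n\le M}\rho^nv^{(n)}$ is the {\it quasisolution of order $M$}.
\smallskip

\noindent{\it Earlier work.}
The main theorem of \cite{DK1} says that for $L\ge\nu^{-2-\varkappa}$ the spectrum of $A^2$ is $O(\eps^2)$-close to $m$. In \cite{DK2} this is extended to $A^M$ with $2\le M\le d$, with the same accuracy. The obstacle to going further is that for $k>2d$ some Feynman diagrams in $\fn^k$ are much larger than $\nu^{k/2}$. Problem~1.1 of \cite{DK1} asks to prove that their sum is nevertheless $O(\nu^{k/2})$.

Exact solutions of the damped/driven equation have been treated only below the critical scaling. Grande and Hani \cite{GH} allow $d\ge2$, $0<r_*\le1$ and random initial data. They reach times which are shorter than the kinetic time by a power of $L$. For fast times $t\le L$, as in the present paper, they need $t$ to be below the square root of the kinetic time. They expect that their result extends to the kinetic time, but do not prove this. Dymov \cite{D} considers the iterated limit $\nu\to0$, $L\to\infty$ of \cite{DKMV}, also under a subcritical scaling.

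For the equation without force and damping, with random initial data, Deng and Hani reached the kinetic time \cite{DH1,DH2} and then the whole lifespan of the kinetic solution \cite{DH3}. There $d\ge3$, and the strength of the nonlinearity is a fixed negative power of $L$.

\subsection{The results}
For functions on $\Z^d_L$ the supremum in $|\cdot|_r$ is taken over the lattice. Constants may depend on $d,b,\ga,\varkappa$ and $r$. They never depend on $\nu,L,\eps,T,\tau$. We put $m^{k/2}=0$ for odd $k$.
\medskip

\noindent{\bf Theorem A.} {\it Let $d\ge2$. For every $k\ge0$ there is $c_k>0$ such that for every $r$
$$
\big|\nu^{-k/2}\fn^k(\tau)-m^{k/2}(\tau)\big|_r\le C_{k,r}\,\nu^{c_k}\qquad\forall\,\tau\ge-T .
$$}

In particular $|\fn^k|_r\le C_{k,r}\nu^{k/2}$, which solves Problem~1.1 of \cite{DK1}. The next theorem shows that quasisolutions of higher order approximate $m$ better.
\medskip

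\noindent{\bf Theorem B.} {\it Let $d\ge2$. For every $M$ and $r$ there are $\eps_r,c_M>0$ such that for $\eps\le\eps_r$
$$
\big|\,\EE|A^M(\tau)|^2-m(\tau)\big|_r\le C_{M,r}\big(\eps^{\lfloor M/2\rfloor+1}+\nu^{c_M}\big)\qquad\forall\,\tau\ge-T .
$$}

Both theorems hold for all $L$ as in \eqref{scaling} and all $T\le\infty$. So they also hold if the limit $L\to\infty$ is taken first. For $M=2$ Theorem~B gives the estimate of \cite{DK1} in a larger range of $L$.
\medskip

\noindent{\bf Theorem C (Main theorem).} {\it Let $d\ge3$ and $r_*>d/2$, so that \eqref{nls} is globally well posed. There is $c=c(\varkappa)>0$, and for every $r$ there are $\eps_r,\nu_r>0$, such that
\begin{equation}\label{main}
|\mathcal N(\tau)-m(\tau)|_r\le C_r\,\nu^{1/100}
\end{equation}
whenever $0<\eps\le\eps_r$, $\nu\le\nu_r$ and
$$
\nu^{-1-\varkappa}\le L\le\exp(\nu^{-c}),\qquad0\le\tau+T\le\exp(\nu^{-c}).
$$
If $0<r_*\le d/2$, then the solution exists on this time interval on an event of probability at least $1-\exp(-\nu^{-c})$, and \eqref{main} holds with the expectation restricted to that event.}
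\medskip

We estimate the formal series up to the order $\nu^{-2c}$. The large diagrams come from interactions with small momentum transfer. We collect these interactions into a slowly varying real potential and cut every diagram at its potential vertices. Galilean invariance shows that each resulting piece depends smoothly on its overall momentum. This gives a single cancellation, valid for pieces of any shape: the contributions of the earliest action of the potential cancel in pairs (Section~\ref{s:cancel}). The pieces themselves are estimated by removing their vertices one at a time (Sections~\ref{s:elim} and~\ref{s:sums}).

Several ingredients are borrowed. Our graphs are the molecules of Deng and Hani, and our melonic diagrams correspond to their regular couples. The special role of ladders and the idea of a rigidity statement like Lemma~\ref{l:elim} come from \cite{DH1}. The use of an approximate inverse for the linearised equation follows \cite{DH2}. That paper also cuts molecules and finds cancellations between explicitly classified large diagrams (vines); Section~\ref{s:cancel} plays the same role here without a classification. Counting free momenta vertex by vertex goes back at least to \cite{LS}. The coordinates in \eqref{euler} are those of \cite{DK2}, and \eqref{dyson} are the classical equations of Wyld \cite{W,ZL}.

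\subsection{Conclusions}
$\bullet$ For $d\ge3$ the WKE describes the exact solution under the critical scaling. No truncation is needed, and the error tends to zero for fixed $\eps$.

$\bullet$ Since $m(\tau)$ converges exponentially to the steady state of \eqref{wke} (see \cite[Section~4]{DK1}), the spectrum $\mathcal N$ stays close to that state during a stretched exponential time.

$\bullet$ We do not prove \eqref{main} for $d=2$, or for $L$ or $\tau+T$ larger than $\exp(\nu^{-c})$. In particular, nothing is claimed about the stationary measure. In these cases we have only Theorems~A and~B. Large $\eps$ and the periods $\nu^{-1/2}\ll L\le\nu^{-1}$ are not treated.

\subsection{Notation}
We write $\lan x\ran=(1+|x|^2)^{1/2}$. The symbol $\sum^\circ$ is a sum over $\Z^d_L$ with a factor $L^{-d}$ for each free variable. Graphs may have loops and multiple edges. A {\it circulation} on an oriented graph is a $\Z^d_L$-valued function on the edges which satisfies Kirchhoff's law. We fix $\phi\in C_0^\infty(\R^d)$ such that the functions $\phi_p=\phi(\cdot-p)$, $p\in\Z^d$, form a partition of unity.

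\section{Formal decomposition of solutions and its diagrams}\label{s:diag}

\subsection{Hard and soft interactions}
The amplitude enters $\rho^nv^{(n)}$ only through the factor $\eps^{n/2}$. So in Sections~\ref{s:diag}--\ref{s:cancel} we take $\eps=1$ and set
$$
\la=\sqrt\nu,\qquad\delta=1/10,\qquad q_0=\la^{1-\delta}.
$$
For $d=2$ a smaller $\delta$ will be chosen in Section~\ref{s:d2}. Let $\chi_0$ be smooth and even, $0\le\chi_0\le1$, with $\chi_0(q)=1$ for $|q|\le1$ and $\chi_0(q)=0$ for $|q|\ge2$. Put
$$
\chi(q)=\chi_0(q/q_0),\qquad\chi^*(q)=\chi(q)\mathbf 1_{q\ne0},\qquad h=1-\chi(s_1-s_3)-\chi(s_2-s_3).
$$
In the fast time $t$ the variables $a_s=e^{-it|s|^2}v_s$ satisfy
$$
\partial_ta_s+\nu\ga_sa_s=i\la L^{-d}\!\!\sum_{s_1+s_2=s_3+s}\!\!\big(h+2\chi^*(s_2-s_3)\big)a_{s_1}a_{s_2}\bar a_{s_3}e^{it\omega}+\sqrt\nu\,b\,\partial_t\beta_s,
$$
where $\omega=|s_1|^2+|s_2|^2-|s_3|^2-|s|^2$. We call the term with $h$ {\it hard} and the term with $\chi^*$ {\it soft}. The soft term is the multiplication by a real potential. The same potential enters the equation for $\bar a$ with the opposite sign.

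\subsection{Diagrams}
We iterate the Duhamel formula and apply the Wick theorem. This gives
$$
\nu^{-n/2}\,\EE v_s^{(k_1)}\bar v_s^{(k_2)}(\tau)=\sum_{\cF}I_s(\cF),\qquad n=k_1+k_2 .
$$
A {\it diagram} $\cF$ consists of two ordered ternary trees with $k_1$ and $k_2$ inner vertices, each marked hard or soft, and a pairing of the $a$-leaves with the $\bar a$-leaves. We draw it as a graph whose edges are called {\it lines}. Each line has an upper end $e^+$ and a lower end $e^-$. The vertices are of four kinds.
\begin{itemize}
\item The two-valent {\it root}, with time $t=\tau/\nu$, joins the two trees.
\item A two-valent {\it source} joins two paired leaves. Its coefficient is $c_v=2\nu$, and its time is the integration variable in the It\^o isometry.
\item A hard vertex is four-valent, with $c_v=\pm i\la h$.
\item A soft vertex is split into two two-valent vertices with a common time. The {\it kick} lies on the line from $a_{s_1}$ to $a_s$, or from $\bar a_{s_1}$ to $\bar a_s$. The {\it density} joins the other two lines. Their joint coefficient is $\pm2i\la\chi^*(q)$, with the plus sign if the kick lies on an $a$-line.
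\end{itemize}
Orient the $a$-lines upwards and the $\bar a$-lines downwards. Then every vertex has as many incoming lines as outgoing ones. The lines carry momenta $k_e\in\Z^d_L$, equal to $s$ at the root. The momentum is conserved at each vertex, except that it increases by $q$ at a kick and decreases by $q$ at the corresponding density. We have
\begin{equation}\label{amp}
I_s(\cF)=\int\prod dt_v\ \ns\ \prod_vc_ve^{it_v\Omega_v}\prod_ef_e(t_{e^+}-t_{e^-},k_e),
\end{equation}
$$
\Omega_v=\sum_{\rm incoming}|k_e|^2-\sum_{\rm outgoing}|k_e|^2,\qquad f_e(l,k)=\mathbf 1_{l>0}\,e^{-\nu\ga_kl}.
$$
For one of the two lines of each source, $f_e$ has the additional factor $b(k)^2$. All times are $\ge-T/\nu$, and there are $n$ free momenta.

If at a hard vertex $k$ is an incoming momentum and $k',k''$ are the outgoing ones, then $h=1-\chi(k-k')-\chi(k-k'')$. So $h$ and $\Omega_v$ do not change when the four momenta are shifted by one vector. This is the Galilean invariance.

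\subsection{Clusters and skeletons}\label{s:skel}
The connected components of the graph of $\cF$ are called {\it clusters}. The {\it cluster graph} has the clusters as its nodes. For each soft vertex it has an edge from the cluster of the density to the cluster of the kick. Going up from any vertex of a cluster we arrive at one of its densities or at the root. Hence from every cluster there is a directed path to the root cluster. The soft momenta $q$ form a circulation on the cluster graph. If this graph has a bridge, then $I_s(\cF)=0$, since $\chi^*(0)=0$.

We recall a standard fact (see e.g.\ \cite{NI}). In a connected graph without bridges, call two vertices equivalent if they cannot be separated by deleting two edges. Contracting the classes we get a {\it cactus}, that is, a connected graph in which each edge lies on exactly one cycle. Take a class $c$ and replace each cycle of the cactus through $c$ by an edge between the vertices at which this cycle is attached. The resulting graph on $c$ is 3-edge-connected.

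Apply this to a cluster. All its cuts are even, so it has no bridges. The two-valent vertices form one-point classes. Every other class $c$ gives an oriented 4-regular, 4-edge-connected graph with $n_c$ hard vertices, which we call a {\it skeleton}. A skeleton with $n_c=1$ is a vertex with two loops. A skeleton with $n_c=2$ is a quadruple edge and is called a {\it melon}.

For fixed soft momenta, the momenta in a cluster are $k_e=k^0_e+z_e$, where $k^0$ is a particular solution and $z$ is a circulation. A circulation is constant along each cycle of the cactus, so it induces a circulation on each skeleton. Choose an edge $e_0$ in each skeleton $c$, and let $z^c$ be the induced circulation minus its value on $e_0$. Let $z_0$ be the value of $z$ on one chosen line. The cycles and the classes of a cactus form a tree, so
\begin{equation}\label{coord}
z\mapsto\big(z_0,(z^c)_c\big)\quad\text{is a bijection.}
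\end{equation}
In the root cluster $z_0$ is fixed by $s$. By the Galilean invariance, $h$ and $\Omega_v$ for $v\in c$ depend on $z$ only through $z^c$. At the two-valent vertices $\Omega_v$ is an affine function of $z$.

\subsection{The main estimate}
A diagram is {\it melonic} if it has no soft vertices and all its skeletons are melons. Its order $n$ is then even.

\begin{theorem}\label{t:diag}
Let $d\ge3$. There is $c_0=c_0(\varkappa)>0$ such that for every $r$, for $\nu\le\nu_r$ and for $n=k_1+k_2\le\nu^{-c_0}$,
$$
\sum_{\rm melonic}|I_s(\cF)|\le C^{n+1}\lan s\ran^{-r},\qquad\Big|\sum_{\rm other}I_s(\cF)\Big|\le C^{n+1}\nu^{1/100}\lan s\ran^{-r}.
$$
The constants $C$ and $\nu_r$ depend on $b$ only through a bound for finitely many Schwartz seminorms of $b^2$, determined by $d$ and $r$.

If $d=2$, then for each fixed $n$ and small $\delta$ the same holds with constants depending on $n$ and with some $c_n>0$ in place of $1/100$.
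\end{theorem}

The proof occupies Sections~\ref{s:elim}--\ref{s:cancel}.

\section{Elimination of vertices}\label{s:elim}

Let $G$ be a skeleton with $n\ge3$ vertices. It has no loops and no triple edges. Delete an edge $e_0$. The remaining graph is connected, has no bridges, and has cycle rank $n$. We dismantle it in steps. A {\it rung} is a pair of vertices of degree 3 in the current graph which are joined by a double edge. At each step we perform the first available operation from the list:
\begin{itemize}
\item[(I)] remove a vertex of degree 2;
\item[(II)] remove a vertex of degree 3 which is not in a rung;
\item[(III)] remove a rung.
\end{itemize}
Then we delete all bridges and discard the isolated vertices, which we call {\it passive}. Each connected component of the current graph has a vertex of degree less than 4, so the process continues until nothing is left.

The removed vertex or rung $X$ is joined to the rest of its component by two or three edges. This rest is connected, since otherwise there would be a bridge. Thus the cycle rank drops by 1, 2 and 2 in the three cases. Accordingly we choose as {\it free momenta}: in (I), the momentum of one edge at $X$; in (II), those of two edges at $X$; in (III), those of one outer edge and of one of the two parallel edges. We call the last one the {\it inner} momentum.

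The free momenta parametrise the circulations which vanish on $e_0$. The momenta of the edges deleted at a given step are determined by the free momenta of this step and of the earlier ones. An inner momentum affects only its own double edge.

Let $g,n_2,n_3$ be the numbers of steps (I), (II), (III), and let $n_0$ be the number of passive vertices. Counting cycles and vertices we get
\begin{equation}\label{count}
n=g+2n_2+2n_3,\qquad n_0=n_2 .
\end{equation}

\begin{lemma}\label{l:elim}
For each $G$ the process can be run so that:

a) $g\ge1$ and $n_2\le12g$;

b) $g\ge2$, unless $G$ is a triangle with doubled edges or the complete graph $K_5$;

c) up to isomorphism, at most $(Cn)^{Cg}$ graphs $G$ have given $n$ and $g$, where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
a) Consider one step. In the rest of the component of $X$, contract each maximal bridgeless piece to a node. We get a tree. Its nodes are the passive vertices of this step and some number $\kappa$ of surviving pieces. Adding $X$ as one more node gives a bridgeless graph. In that graph the sum of $(\deg-2)$ over the nodes of the tree equals $\deg X-2$. So all these nodes have degree 2, except for one node of degree 3 in a step (II). This has three consequences.
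\begin{enumerate}
\item The surviving vertices lose at most $2\kappa+1$ half-edges.
\item The passive vertices had degree 2, except for at most one in a step (II).
\item In steps (II) and (III) we have $\kappa\ge1$. If $\kappa=1$, then no bridges and no passive vertices appear.
\end{enumerate}
To check (3), note that at these steps there are no vertices of degree 2. A passive vertex of degree 3 would be joined to $X$ by a triple edge if $\kappa=0$, and would form a rung with $X$ if $\kappa=1$.

A step changes the number of components by $\kappa-1$, and this number goes from 1 to 0. By (3), $g\ge1$ and $\sum(\kappa-1)_+\le g-1$. Call a step special if it is of type (I), or precedes a step of type (I), or has $\kappa\ge2$. There are at most $3g$ special steps, and by (1) the surviving vertices lose at most $11g$ half-edges in them. A vertex can acquire degree 2 only at a special step. So (2) and (3) give $n_2=n_0\le12g$.

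b) Let $n\ge4$, and let $G$ have a double edge $vw$. Take for $e_0$ another edge at $v$, and remove $v$ first. If $\kappa\ge2$, then $g\ge2$. Otherwise $w$ has degree 2. The next step is then of type (I) and leaves the cycle rank $n-3\ge1$, so again $g\ge2$.

Now let $G$ have no double edges and let $g=1$. Then all steps but the last are of type (II) with $\kappa=1$. Before the last of them the graph is simple, has cycle rank 3 and has all degrees $\ge3$. So it is $K_4$. The final cycle is a triangle, hence $n_0=2$ and $n=5$.

c) Suppose that a step (III) has $\kappa=1$ and is followed by another step (III). Before and after it all degrees are $\ge3$, and every vertex of degree 3 lies in a rung. So the outer edges of the removed rung end at two distinct vertices $v',w'$ of degree 4. After the step $v'$ lies in a rung. Its partner cannot have had degree 3 before, because it would then have been in another rung. Hence the partner is $w'$. We call $\{v',w'\}$ the successor of the removed rung.

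By a), all but $O(g)$ steps (III) are of this kind, and only $O(g)$ vertices are not removed in steps (III). So for all but $O(g)$ removed rungs there is a successor which is also removed as a rung. Thus $G$ consists of $O(g)$ ladders (chains of successive rungs) and $O(g)$ other vertices. It is determined by the lengths of the ladders and by a matching of $O(g)$ half-edges.
\end{proof}

We fix one such run for each isomorphism class and write $g(c)$ for the number $g$ of a skeleton $c$. We put $g(c)=1$ if $n_c=1$, and $g(c)=0$ for a melon. For a diagram with $E$ soft vertices let
$$
g(\cF)=E+\sum_cg(c).
$$
So $g(\cF)=0$ exactly for melonic diagrams.

\begin{lemma}\label{l:number}
There are at most $C^{n+1}(Cn)^{Cg}$ diagrams of order $n$ with $g(\cF)=g$.
\end{lemma}
\begin{proof}
Read each cluster starting from one of its two-valent vertices. It becomes a plane tree whose nodes are alternately the classes and the cycles of the cactus. There are at most $C^{n+1}$ choices for the resulting forest, together with the kinds of the two-valent vertices and the numbers $n_c$ and $g(c)$. For each skeleton we choose its graph, using Lemma~\ref{l:elim}, and the half-edge through which it is entered, in $4n_c$ ways. The roles of all half-edges in the two ternary trees can be assigned in at most $C^{n+1}$ ways. Finally, the kicks are matched with the densities in at most $E!$ ways.
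\end{proof}

\section{Oscillating sums for a single cluster}\label{s:sums}

In this section and the next one $\nu$ is small and $n\le\nu^{-\varkappa/4}$.

\subsection{Localisation}
Bound the integrand of \eqref{amp} by its modulus, sum over the momenta of the sources, and integrate the times from the bottom up. This gives
\begin{equation}\label{trivial}
|I_s(\cF)|\le C^{n+1}\la^{-n}\lan s\ran^{-r}.
\end{equation}
On the region where some time is less than $t-\nu^{-1-\varkappa/2}$ we gain a further factor $\exp(-\nu^{-\varkappa/2}/2)$. There are at most $C^{n+1}(n+1)!$ diagrams, so this region contributes at most $\nu\lan s\ran^{-r}$ in total. We discard it. From now on all differences of times are at most $\nu^{\varkappa/2}L$.

Restrict each time $t_v$ to a {\it window} $\{j_v\le\nu(t-t_v)<j_v+1\}$, where $j_v\ge0$ is an integer. Insert a factor $\phi_{p_e}(k_e)$, $p_e\in\Z^d$, for each line. Put
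$$
w=\prod_ee^{-|j_{e^+}-j_{e^-}|/2}\prod_{\rm sources}\lan p\ran^{-r-d-2},\qquad\La=\log\big(\nu^{-1}\max_e\lan p_e\ran\big),
$$
where for a source $p$ is the label of the line carrying $b^2$. The labels of the sources determine the other labels up to $C^{n+1}$ possibilities. Both $\lan s\ran$ and $\max\lan p_e\ran$ are at most $C^{n+1}\prod_{\rm sources}\lan p\ran$. Hence, summing over the labels compatible with the momentum relations,
\begin{equation}\label{wsum}
\sum_{j,p}w\,\max_e\lan p_e\ran\le C^{n+1}\lan s\ran^{-r}.
\end{equation}

Let $w_e$ be the factor of $w$ which belongs to the line $e$. Write
\begin{equation}\label{fourier}
\phi_{p_e}(k)f_e(l,k)=\int\hat f_e(l,y)e^{iy\cdot k}\,dy,\qquad\|\hat f_e(\cdot,y)\|_{BV}\le Cw_e\lan y\ran^{-d-1}.
\end{equation}
Here $\|\cdot\|_{BV}$ is the supremum plus the total variation over the interval of $l$ allowed by the two windows. The estimate holds because, by \eqref{gamma}, for $l>0$
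$$
|\partial_k^\alpha e^{-\nu\ga_kl}|\le C_\alpha e^{-\nu\ga_kl/2},\qquad|\partial_l\partial_k^\alpha e^{-\nu\ga_kl}|\le C_\alpha\nu\ga_ke^{-\nu\ga_kl/2}.
$$
For $|q|\le1$ the estimate also holds for $f_e(l,k+q)$. For the difference $f_e(l,k)-f_e(l,k+q)$ it holds with an extra factor $|q|$.

\subsection{Sums over one momentum}
Denote
\begin{gather*}
\res(\omega)=(\nu+|\omega|)^{-1},\qquad\mu(\xi)=\min(1,\nu+|\xi|),\\
W(k)=1+(q_0+|k|)^{-1},\qquad\Gamma(y)=\lan\operatorname{dist}(y,2\pi L\Z^d)\ran^{-d-1}.
\end{gather*}
By $\psi$ we denote translates of a fixed function from $C_0^\infty(\R^d)$.

\begin{lemma}\label{l:sums}
Let the sums below be taken over balls of bounded radius, and let $J$ be an interval of length at most $\nu^{-1}$. Uniformly in all parameters:

a) $\sum^\circ_kW(k-a)\,\res(2k\cdot\xi+\alpha)\le C\La^2/\mu(\xi)$ and $\sum^\circ_k\res(2|k-a|^2+\alpha)\le C\La^2$;

b) $\sum^\circ_\xi\mu(\xi)^{-1}\le C$ and $\sum^\circ_\xi W(\xi-a)\mu(\xi)^{-1}\le C\La$;

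c) $|\sum^\circ_k\psi(k)e^{ik\cdot y}|\le C\Gamma(y)$ and $\int_J\Gamma(2t\xi+y)\,dt\le C/\mu(\xi)$;

d) if $|l|\le\nu^{\varkappa/2}L$, then $\sum^\circ_\xi\Gamma(2l\xi+y)\le C\lan l\ran^{-d}$ and
$$
\Big|\ns_k\psi(k)e^{2il|k|^2+ik\cdot y}\Big|\le C\lan l\ran^{-d/2}.
$$
\end{lemma}

\begin{proof}
a) Let $\varphi$ be a function on a bounded interval with $|\varphi'|\ge\sigma$. Since $L\ge\nu^{-1}$, we have $L^{-1}\sum\res(\varphi(k))\le C\La/\mu(\sigma)$ for the sum over the points of $L^{-1}\Z$ in this interval. For the first estimate use this in the direction of the largest coordinate of $\xi$. Bound $W$ by the same function of the other $d-1$ coordinates; its sum is at most $C\La$.

For the second estimate, the ball $|k-a|\le\nu$ contributes $O(1)$. In a shell $|k-a|\sim\sigma\le1$ sum first over the largest coordinate of $k-a$. This gives $C\La\sigma^{d-2}$. The region $|k-a|\ge1$ gives $C\La$.

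b) Compare the sums with integrals, using $d\ge2$.

c) The first estimate follows from the Poisson formula. For the second keep only the largest coordinate of $\xi$. The integral is at most $\nu^{-1}$, and also at most $C|\xi|^{-1}(1+|\xi|/\nu L)$.

d) We may assume that $|l|\ge1$. The points $2l\xi$ lie on a lattice of step $2|l|/L\le1$ in a ball of radius at most $L$. This gives the first estimate. The square of the last sum is, by c), at most $C\sum^\circ_{|\xi|\le C}\Gamma(4l\xi)$.
\end{proof}

\subsection{The estimate for a cluster}
Fix the windows, the labels, and the times $t_i$ and momenta $q_i$ of the soft vertices. Then \eqref{amp} factorises over the clusters. Let $\mathcal B$ be the factor of a cluster $B$, without the coefficients of the soft vertices. It is an integral over the times of the hard vertices and the sources of $B$, and a sum over the circulations on $B$. We allow each of these times to be restricted to a subinterval of its window. Let $|B|$ be the number of vertices of $B$, and let $w_B=\prod_{e\in B}w_e$.

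\begin{lemma}\label{l:cluster}
Let $d\ge3$ and $\theta=\la^{\delta/3}\La^{C_0}$, where $C_0$ is a suitable absolute constant. Then
\begin{equation}\label{cluster}
|\mathcal B|\le C^{|B|}\,w_B\prod_{c\subset B}\theta^{g(c)}\int\Gamma\Big(y+2\sum\pm t_iq_i\Big)\,\pi(dy).
\end{equation}
The sum is taken over the densities $(+)$ and the kicks $(-)$ of $B$, and $\pi$ is a probability measure independent of the $t_i$. For the root cluster the integral is replaced by $1$. The right-hand side may be multiplied
\begin{itemize}
\item[(i)] by $|q|$, if one factor $f_e(l,k)$ is replaced by $f_e(l,k)-f_e(l,k+q)$ with $|q|\le1$, and any others by $f_e(l,k+q)$;
\item[(ii)] by $\la^{1+\delta/3}$, if the time intervals of two vertices of one skeleton lie on different sides of some time $t_*$.
\end{itemize}
\end{lemma}

\begin{proof}
Call a skeleton {\it small} if it is a melon, or if it is the skeleton in (ii) and is a doubled triangle or $K_5$. Small skeletons are treated in Step~4.
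\smallskip

{\it Step 1: separation of variables.}
We use \eqref{coord}. As coordinates for $z^c$ we take the free momenta of Section~\ref{s:elim}, or, for small skeletons, the jumps defined in Step~4. Up to a constant, each coordinate is the momentum of a line or a difference of two such momenta. So on the support of $\prod\phi_{p_e}$ it lies in a ball of bounded radius. Insert for each coordinate a cut-off $\psi$ which equals 1 on this ball, and then substitute \eqref{fourier}. At the vertices of the rungs and of the small skeletons we also write $h$ as a superposition of plane waves. The total mass of this superposition is bounded independently of $q_0$.

For fixed times and Fourier variables the sum over the momenta now factorises. There is one sum over $z_0$, and for each skeleton there is a sum
$$
A_c=\ns_{z^c}\prod\psi\ \prod h\ \exp\Big(i\sum_{v\in c}t_v\Omega_v+i\ell_c(z^c)\Big).
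$$
Here only the unexpanded factors $h$ remain, and $\ell_c$ is a real linear form which does not depend on the times of the hard vertices. All the estimates below are uniform in $\ell_c$.

The phase of the sum over $z_0$ is $z_0\cdot(\sum y_e+2\sum\pm t_iq_i)$. By Lemma~\ref{l:sums}c this gives the integral in \eqref{cluster}, where $\pi$ is the normalised image of $\prod\lan y_e\ran^{-d-1}dy_e$ under the map $(y_e)\mapsto\sum y_e$. Each source gives $2\nu\cdot\nu^{-1}$. Assertion (i) will follow from the remark after \eqref{fourier}.
\smallskip

{\it Step 2: integration in time.}
In the skeletons which are not small, call a vertex {\it essential} if it is removed at a step (I) or (II), or if it is the only vertex. By Lemma~\ref{l:elim}, a skeleton has at most $13g(c)$ essential vertices. We integrate over their times, keeping all the other times fixed.

On the support of the cut-offs $|\Omega_v|\le R:=C(n+1)^2\max\lan p_e\ran^2$. Write each essential time as $t_v=(i_v+\sigma_v)/R$ with $i_v\in\Z$ and $\sigma_v\in[0,1)$, and fix the $\sigma_v$. Let $\varphi$ be supported in an interval of length $2/\nu$, with $\|\varphi\|_{BV}\le1$. By Abel summation, on any progression with step $1/R$,
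$$
\varphi(l_0+j/R)=\int_{-\pi R}^{\pi R}\tilde\varphi(\omega)e^{ij\omega/R}\,d\omega,\qquad|\tilde\varphi(\omega)|\le C\res(\omega).
$$
Apply this to $\hat f_e$ for each line with an essential end. The sums over the $i_v$ then become independent geometric sums. Such a sum, divided by $R$, is at most $C\res(\Omega_v-\alpha_v)$. Here $\alpha_v\in[-\pi R,\pi R]$ is a signed sum of the frequencies $\omega$ modulo $2\pi R$. The integrals over the $\omega$ cost at most $(C\La)^4$ for each essential vertex.

The remaining functions $\hat f_e$ are bounded by their suprema. We keep the sums over the inner momenta of the rungs and the sums $A_c$ of the small skeletons, and bound everything else by its modulus. This is legitimate because the essential $\Omega_v$ and the unexpanded factors $h$ do not depend on the inner momenta. The result is a product over the skeletons. We estimate its factors uniformly in the $\alpha_v$.
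\smallskip

{\it Step 3: skeletons which are not small.}
We sum over the free momenta from the last step of the elimination to the first.

At a step (I), suppose first that the two edges at $v$ are both incoming or both outgoing. Then $\Omega_v=\pm2|k-a|^2+{\rm const}$, and the sum is at most $C\La^2$. Otherwise $\Omega_v=\pm2k\cdot\xi+{\rm const}$. The difference $\xi$ of the two momenta at $v$ is fixed by the earlier steps, and $h=1-\chi(\xi)-\chi(k-a)$. If $|\xi|\ge q_0$, we use Lemma~\ref{l:sums}a. If $|\xi|<q_0$, then $h$ restricts $k$ to a ball of radius $2q_0$, and the sum is at most $C\nu^{-1}q_0^d\le C/q_0$. In both cases the sum is at most
\begin{equation}\label{stepI}
C\La^2W(\xi)\le C\La^2/q_0 .
\end{equation}

At a step (II), two of the three edges form an incoming--outgoing pair. Take as variables the momentum $k$ of one of them and the difference $\xi$ of their momenta. Up to a sign and a shift, $\xi$ is the momentum of the third edge. Again $\Omega_v=\pm2k\cdot\xi+{\rm const}$, so Lemma~\ref{l:sums}a,b gives $C\La^3$.

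At a step (III) we also integrate over the times $t_v,t_{v'}$ of the rung. Suppose that the parallel edges have opposite orientations. Then the phase is linear in the inner momentum, and the sum over it is at most $C\Gamma(2t_{v'}\xi+y)$. Here $y$ does not depend on $t_{v'}$, and $\xi$ is the momentum of the outer edge at $v'$, up to a sign and a shift. By Lemma~\ref{l:sums}c,b, the integral over $t_{v'}$ and the sum over $\xi$ give a constant. If the parallel edges have the same orientation, then by Lemma~\ref{l:sums}d the inner sum is at most $C\lan t_v-t_{v'}\ran^{-d/2}$. This is integrable since $d\ge3$. In both cases the step gives $C\nu^{-1}$, with no logarithm.

Each passive vertex gives $\nu^{-1}$.

For $n_c=1$ there is a single step (I), and we get $C\La^C\la/q_0\le C\theta$.

For $n_c\ge3$ we do better at the first step (I) of the elimination, by keeping the factor $W(\xi)$ in \eqref{stepI} if it occurs. The vector $\xi$ is an affine function, with integer coefficients, of the free momenta of the earlier steps. It does not depend on the inner momenta. It is not constant, since otherwise two edges would form a cut of the skeleton. Take the last step on whose momenta it depends. This step is of type (II) or (III), and there $W(\xi)\le W(k'-a)$ for one of the two summation variables $k'$. By Lemma~\ref{l:sums}a,b this factor costs at most $C\La$. So only $g-1$ factors $q_0^{-1}$ appear. By \eqref{count} the skeleton contributes at most
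\begin{equation}\label{skel}
C^{n_c}\La^{Cg}\,\la^{n_c}\nu^{-n_0-n_3}q_0^{1-g}=C^{n_c}\La^{Cg}\,\la^{1+\delta(g-1)} .
\end{equation}
This is at most $C^{n_c}\theta^g$. If $g\ge2$, it is at most $C^{n_c}\la^{1+\delta/3}\theta^g$. By Lemma~\ref{l:elim}b this proves (ii) when the skeleton in (ii) is not small.
\smallskip

{\it Step 4: small skeletons.}
Fix an oriented Euler circuit of $c$ which starts with $e_0$. Let $z_v$ be the jump of $z^c$ at the first passage through $v$. At the second passage the jump is $-z_v$. The $z_v$ are coordinates for $z^c$. The quadratic part of $\Omega_v$ is the scalar product of $2z_v$ with the sum of the jumps between the two passages. Therefore
\begin{equation}\label{euler}
\sum_vt_v\Omega_v=2\sum_{v<v'}\alpha_{vv'}(t_v-t_{v'})\,z_v\cdot z_{v'}+\text{affine terms},
\end{equation}
where $\alpha_{vv'}=\pm1$ if $v$ and $v'$ alternate along the circuit, and $\alpha_{vv'}=0$ otherwise. If they alternate, sum over $z_v$ and then over $z_{v'}$. Lemma~\ref{l:sums}c,d gives $|A_c|\le C\lan t_v-t_{v'}\ran^{-d}$.

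The circuit of a melon is $1212$. That of a doubled triangle is $123123$ or $123132$. An Eulerian orientation of $K_5$ is a regular tournament, which is unique up to isomorphism, and we take the circuit $0123402413$. In each case the first vertex alternates with all the others. So $|A_c|\le C\lan S\ran^{-d}$, where $S$ is the diameter of the set of times of $c$. In particular, a melon contributes at most $C\la^2\nu^{-1}=C$.

In case (ii) we have $S\ge|t_v-t_*|$ for all $v\in c$. So a melon contributes at most $C\la^2\log^2\nu^{-1}$, and a doubled triangle at most $C\la^3\La^3$.

In $K_5$ the vertex 1 alternates only with 0 and 3, and the vertex 4 only with 0 and 2. Summing over $z_1,z_4$ and then over $z_3,z_2$ we get $|A_c|\le C\lan t_1-t_3\ran^{-d}\lan t_2-t_4\ran^{-d}$. A weighted geometric mean of the two bounds gives
$$
|A_c|\le C\big(\lan t_1-t_3\ran\lan t_2-t_4\ran\lan t_1-t_*\ran\lan t_2-t_*\ran\big)^{-1}.
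$$
So $K_5$ contributes at most $C\la^5\nu^{-1}\La^4=C\la^3\La^4$. All three bounds are at most $C\la^{1+\delta/3}\theta^{g(c)}$.
\end{proof}

\section{Cancellations and proof of Theorem \ref{t:diag}}\label{s:cancel}

\subsection{The earliest kick}
By Lemma~\ref{l:cluster} a cluster is of size $O(1)$, while a soft vertex costs $\la\nu^{-1}=\la^{-1}$. Each cycle of the cluster graph brings a factor $q_0^d$. This is not enough for clusters with only one outgoing edge, and for them we need a cancellation.

Call a cluster {\it simple} if it is not the root cluster and has exactly one density. We may assume that it has a kick, since otherwise $I_s(\cF)=0$. Decompose the domain of integration by specifying, in each simple cluster, which kick is the earliest and which set $P$ of vertices is earlier than this kick. A diagram with these data is {\it decorated}. A diagram has at most $C^{n+1}$ decorations.

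Consider one simple cluster. Let $t_*$ and $q$ be the time and the momentum of its earliest kick. The set $P$ contains only hard vertices and sources. The cluster is {\it split} if some skeleton has vertices both in $P$ and outside $P$. Then Lemma~\ref{l:cluster}(ii) applies.

Suppose that the cluster is not split. Erase the earliest kick, merging its two lines into one line $e$. Every line between $P$ and its complement has its lower end in $P$, and $e$ is such a line. The complement is connected, since from each of its vertices we can go up to the only density. Both sets are unions of classes.

In the cactus, take the connected component of $P$ which contains the lower end of $e$. Let $P'$ be the corresponding set of vertices. Exactly two lines leave $P'$. Indeed, a single line would be a bridge, and three lines would give two cycles of the cactus with a common edge. Let these lines be $e$ and $e'$. One of them enters $P'$ and the other leaves it, so one is an $a$-line and the other is an $\bar a$-line.

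Move the kick from $e$ to $e'$, together with the subtrees below its density. This is an involution without fixed points on the decorated diagrams. It preserves the cluster graph and the skeletons. It also preserves $k_1$ and $k_2$, because the whole cluster lies below one density.

Let us compare the two diagrams, assuming that $e$ is the $a$-line. Mark the time $t_*$ on both $e$ and $e'$ by two-valent vertices. In both diagrams the momenta above the marks are $k+q$ on $e$ and $k$ on $e'$, for some $k$. If the kick is on $e$, both momenta below the marks equal $k$. If it is on $e'$, both equal $k+q$. The phase of the kick is $t_*(|k|^2-|k+q|^2)$ in both cases, and the coefficients have opposite signs.

The shift of all momenta below the marks by $q$ is a bijection between the two sets of summation. It changes neither $h$ nor $\Omega_v$ at the vertices of $P'$. So the sum of the two amplitudes equals the first one, with the product over the lines below the marks replaced by
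\begin{equation}\label{ward}
\prod f_{e''}(l_{e''},k_{e''})-\prod f_{e''}(l_{e''},k_{e''}+q).
\end{equation}
Telescoping \eqref{ward} gives at most $C|B|$ terms, and Lemma~\ref{l:cluster}(i) applies to each of them.

The involutions for different clusters commute. We sum over each orbit of the group which they generate, and then localise as in Section~\ref{s:sums}. An orbit gives at most $C^{n+1}$ terms. In each term, every simple cluster satisfies \eqref{cluster} with the additional factor
\begin{equation}\label{gain}
|q|+\la^{1+\delta/3}\le Cq_0,
\end{equation}
where $q$ is the momentum of its earliest kick.

\subsection{Summation for $d\ge3$}\label{s:summ}
Consider one such term, with fixed windows and labels. Let it have $E$ soft vertices and $V$ clusters besides the root cluster. The cycle rank of the cluster graph is $\ell=E-V$. Among the $V$ clusters let $V_1$ be simple with one kick, let $V_2$ be simple with several kicks, and let $V_3$ be not simple. Counting the densities gives $E\ge V+V_3$. Counting the kicks gives $E\ge V_1+2V_2$. Hence
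\begin{equation}\label{euler2}
V_3\le\ell,\qquad V_2\le\ell+V_3\le2\ell,\qquad E\le V_1+4\ell .
\end{equation}

We integrate over the soft times. We keep the factors $\Gamma$ only for the $V_1$ clusters. These clusters form an acyclic subgraph of the cluster graph, since each of them has one outgoing edge and a directed path to the root. Integrate over the times of their densities, starting with the clusters nearest to the root. At each stage the integration variable occurs in only one factor $\Gamma$. The kick and the density of such a cluster have the same momentum $q$. By Lemma~\ref{l:sums}c and \eqref{gain}, the soft vertex gives
$$
C\la\,\mu(q)^{-1}\big(|q|+\la^{1+\delta/3}\big)\le C\la^{\delta/3}.
$$

A soft vertex which leaves one of the $V_2$ clusters gives $C\la\nu^{-1}q_0=C\la^{-\delta}$. Each of the other $\ell+V_3$ soft vertices gives $C\la^{-1}$. The sum over the soft momenta gives $(Cq_0^d)^\ell$. By \eqref{euler2}, since $d\ge3$ and $\delta=1/10$, the product of these factors is at most
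$$
C^E\la^{\delta V_1/3}\la^{-2\delta\ell}\la^{-2\ell}\la^{3(1-\delta)\ell}=C^E\la^{\delta V_1/3+\ell/2}\le C^E\la^{\delta E/3}.
$$
So the term is bounded by $C^{n+1}w\,\theta^{g(\cF)}$.

We have $\la^{\delta/3}=\nu^{1/60}$, and $\La^j\le(2j\log\nu^{-1})^j\max\lan p_e\ran$ for $j\ge1$. By \eqref{wsum} and Lemma~\ref{l:number}, the diagrams with $g(\cF)=g$ contribute at most
$$
C^{n+1}\Big(\nu^{1/60}(Cn\log\nu^{-1})^{C_1}\Big)^g\lan s\ran^{-r},
$$
where $C_1$ is an absolute constant. For $g=0$ no cancellation was used, and we get the first estimate of Theorem~\ref{t:diag}. If $n\le\nu^{-c_0}$ with small $c_0\le\varkappa/4$, then summation over $g\ge1$ gives the second estimate. The function $b$ was used only in \eqref{trivial} and \eqref{fourier}.

\subsection{The case $d=2$}\label{s:d2}
Now $n\ge1$ is fixed, and we take $\delta\le\min(1/10,1/4n)$. In the proof of Lemma~\ref{l:cluster} we regard only melons as small. The only other change is that a rung with equally oriented edges costs an extra factor $\La$. So \eqref{skel} holds up to a factor $\La^n$. A melon still contributes $O(1)$, and it contributes $O(\la^2\La^2)$ in case (ii). Hence, up to powers of $\La$, each skeleton other than a melon gives at most $\la^\delta$, and each simple cluster gains the factor $q_0$. This settles the case $E=0$.

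Let $E\ge1$. Then we may assume that $\ell\ge1$. If we do not use the factors $\Gamma$, the soft vertices give
$$
C\la^{-\delta(V_1+V_2)}\la^{-\ell-V_3}q_0^{2\ell}\le C\la^{\ell-V_3-2\delta n}.
$$
If $V_3=0$, this is at most $C\la^{1/2}$.

If $V_3\ge1$, take a cluster which is neither simple nor the root cluster, and an edge going from it to another cluster. Integrate over the time of this edge using $\Gamma$. This replaces $\nu^{-1}$ by $C/\mu(q)$. The edge is not a bridge, so its momentum $q$ can be taken as one of the $\ell$ free soft momenta. Since $\sum^\circ_{|q|\le2q_0}\mu(q)^{-1}\le Cq_0$, we gain the factor $C\nu/q_0\le C\la$. The bound is again $C\la^{1/2}$.

The powers of $\La$ are absorbed as before. Theorem~\ref{t:diag} is proved. \qed

\section{Melonic diagrams and wave kinetic equation}\label{s:mel}

\subsection{Equations for the melonic sums}
We restore $\eps$, so that a hard vertex has the coefficient $\pm i\sqrt{\eps\nu}\,h$. All objects in this section are power series in $\eps$. An estimate $X=O(Y)$ means that the $j$-th coefficient of $X$ is at most $C^{j+1}Y$. Complex conjugation acts on the coefficients.

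Let $Q_s(t,t')$ be the sum of the melonic diagrams for $\EE a_s(t)\bar a_s(t')$. Let $G_s(t,t')$ be the sum of the chains which go up from $t'$ to $t$ and consist of $a$-lines and melons, with melonic insertions in the edges of these melons. Put $G^0_s(t,t')=\mathbf 1_{t>t'}e^{-\nu\ga_s(t-t')}$ and
$$
\cT_l(f_1,f_2,f_3)(s)=\ns_{x,y}h^2e^{-2il\,x\cdot y}f_1(s+x)f_2(s+y)f_3(s+x+y),
$$
where $h=1-\chi(x)-\chi(y)$. Then
\begin{equation}\label{dyson}
\begin{gathered}
G=G^0+G^0\Sigma G,\qquad Q=G\,(2\nu b^2+\Phi)\,G^*,\\
\Phi=2\eps\nu\,\cT_{t-t'}(Q,Q,\bar Q),\\
\Sigma=2\eps\nu\big(\cT_{t-t'}(Q,Q,\bar G)-2\cT_{t-t'}(G,Q,\bar Q)\big).
\end{gathered}
\end{equation}
In the first line the products are compositions of integral operators in time on $[-T/\nu,\infty)$, for fixed $s$. In the other two lines all kernels are evaluated at $(t,t')$.

To see \eqref{dyson}, follow the cycle of the cactus through the root. Every other class on it is the lower end of at least one of its two lines on the cycle. So the cycle consists of two descending chains which meet in one class. That class is a source, or a melon whose three other edges are correlations; the latter gives $\Phi$. In each melon on the chains, the upper line of the lower vertex begins a chain $G$ or $\bar G$ which ends at the upper vertex. The other two edges are correlations. This gives $\Sigma$. The factor 2 counts the two ways of matching $a_{s_1}$ and $a_{s_2}$.

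The equations define $Q$ and $G$ for all $s\in\R^d$. We use the norms
$$
[f]_r=\sup_{p\in\Z^d}\lan p\ran^r\int\lan y\ran\,|\widehat{\phi_pf}(y)|\,dy .
$$
They satisfy $|f|_r+|\nabla f|_r\le C[f]_r$ and $[ff']_{r+r'}\le C[f]_r[f']_{r'}$. Let $\zeta(l)=\lan l\ran^{-d}$ for $|l|\le\nu^{-1-\varkappa/2}$, and $\zeta(l)=1$ otherwise. For small $\nu$ and $r>d$,
\begin{equation}\label{melon}
[\cT_l(f_1,f_2,f_3)]_r\le C\zeta(l)\,[f_1]_r[f_2]_r[f_3]_r .
\end{equation}
If $0\le\sigma<r-d$, the same holds with $[\cdot]_{-\sigma}$ on the left and for any one of the three factors.

Indeed, localise $s$ and the arguments of the $f_i$ near points $p,p_1,p_2,p_3$ of $\Z^d$. Then $p_3=p_1+p_2-p+O(1)$. Insert cut-offs in $x$ and $y$, and expand $\phi_{p_i}f_i$ and $h^2$ in plane waves. We get plane waves in $s$, multiplied by double sums which are at most $C\zeta(l)$ by Lemma~\ref{l:sums}c,d. It remains to sum over $p_1$ and $p_2$. For the continuous version of $\cT_l$ with $h=1$, the same argument gives $\lan l\ran^{-d}$ for all $l$.

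We have $[G^0(t,t')]_0\le Ce^{-3\nu(t-t')/4}$ and $\int\zeta(l)e^{-\nu|l|/2}dl\le C$. So in the norms $\sup e^{\nu|t-t'|/2}[\cdot]_0$ for $G$ and $\sup e^{\nu|t-t'|/2}[\cdot]_r$ for $Q$, the right-hand sides of \eqref{dyson} are bounded polynomial maps. The terms in which $G$ or $Q$ is fed back carry the factor $\eps$. The method of majorants gives, for every $r$,
\begin{equation}\label{GQ}
[G(t,t')]_0+[Q(t,t')]_r=O(e^{-\nu|t-t'|/2}).
\end{equation}

\subsection{Passage to the limit}
Put $\tilde m(\tau)=Q(t,t)$, where $t=\tau/\nu$. Its coefficients $\tilde m^j$ are real. Differentiating \eqref{dyson} we get
\begin{equation}\label{mt}
\dot{\tilde m}=-2\ga\tilde m+2b^2+4\eps\operatorname{Re}\int_0^{t+T/\nu}X(l)\,dl,
\end{equation}
$$
X(l)=\big(\cT_l(Q,Q,\bar G)-2\cT_l(G,Q,\bar Q)\big)\bar Q+\cT_l(Q,Q,\bar Q)\,\bar G,
$$
with all kernels evaluated at $(t,t-l)$. For $t>t'$ we also have
$$
\partial_tG=-\nu\ga G+\Sigma G,\qquad\partial_tQ=-\nu\ga Q+\Sigma Q+\Phi G^*.
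$$
These equations and \eqref{gamma}, \eqref{melon}--\eqref{mt} show that
\begin{equation}\label{lip}
[G(t,t-l)-1]_{-2r_*}+[Q(t,t-l)-\tilde m(\tau)]_r=O(\nu l).
\end{equation}

Let $l_0=\nu^{-1/4}$. Each term of $X$ contains three factors $Q$, which decay as fast as we wish. So all the errors below are valid in the norm $|\cdot|_r$.

If $t+T/\nu\le l_0$, then $\tilde m$ and the kernels $Q$ in \eqref{mt} are $O(\nu l_0)$. So both the integral in \eqref{mt} and $K(\tilde m)$ are $O(\nu^{1/4})$. Otherwise we make the following changes in the integral.
\begin{itemize}
\item Restrict it to $l\le l_0$. By \eqref{melon} the error is $O(l_0^{-1})$.
\item Replace $G$ by 1 and $Q$ by $\tilde m(\tau)$. By \eqref{lip} the error is $O(\nu l_0)$.
\item Replace $h$ by 1. The error is $O(l_0q_0^d)$.
\item Replace the sum over $x,y$ by the integral. The error is $O(l_0^2/L)$.
\item Extend the integration to all $l\ge0$. The error is $O(l_0^{-1})$.
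\end{itemize}
All these errors are $O(\nu^{1/4})$. For a real, continuous and rapidly decaying function $F$ such that the integral over $l$ converges absolutely, the Fourier inversion formula gives
$$
\operatorname{Re}\int_0^\infty dl\iint e^{-2il\,x\cdot y}F\,dx\,dy=\pi\int\frac{dx}{2|x|}\int_{x^\perp}F\,dy .
$$
Therefore
$$
\dot{\tilde m}=-2\ga\tilde m+2b^2+\eps K(\tilde m)+O(\nu^{1/4}),\qquad\tilde m(-T)=0 .
$$

All the series converge for complex $|\eps|\le\eps_r$. The contraction property of \eqref{wke} gives $|\tilde m-m|_r\le C\nu^{1/4}$ in this disc. By the Cauchy estimates,
\begin{equation}\label{coef}
|\tilde m^j(\tau)-m^j(\tau)|_r\le C^{j+1}\nu^{1/4}\qquad\forall\,j\ge0,\ \tau\ge-T .
\end{equation}

\subsection{Proof of Theorems A and B}
The melonic part of $\nu^{-k/2}\fn^k$ is $\tilde m^{k/2}$ for even $k$, and it vanishes for odd $k$. So for small $\nu$ Theorem~A follows from Theorem~\ref{t:diag} and \eqref{coef}. For $\nu$ bounded away from zero it follows from \eqref{trivial}. When $d\ge3$ and $k\le\nu^{-c_0}$ we get more:
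\begin{equation}\label{unif}
|\nu^{-k/2}\fn^k-m^{k/2}|_r\le C^{k+1}\nu^{1/100}.
\end{equation}

In $\EE|A^M_s|^2$ the terms with $k_1+k_2\le M$ give $\sum_{k\le M}\eps^{k/2}\nu^{-k/2}\fn^k_s$. By Theorem~\ref{t:diag}, a term with $k=k_1+k_2>M$ is $O(\eps^{k/2})$ if $k$ is even and $O(\nu^{c_M})$ if $k$ is odd. This proves Theorem~B. \qed

\section{Energy spectra of exact solutions}\label{s:exact}

We prove Theorem~C with $c=c_0/2$. Put
$$
Z=\exp(\nu^{-c}),\qquad N=\lfloor\nu^{-c_0}/2\rfloor,\qquad I=[-T,-T+Z].
$$
For small $\nu$ the numbers $L,\rho,N$ are at most $Z$, while $2^{-N}$ is less than any fixed negative power of $Z$.

Fix $\sigma>\max(d,r)/2$ and let $H^\sigma$ have the norm $\|v\|_\sigma^2=\sum^\circ\lan s\ran^{2\sigma}|v_s|^2$. Let $\mathbb X=L_2(I;H^\sigma)$ and $\mathbb Y=L_6(I;H^\sigma)$. By Young's inequality, $\cY:\mathbb Y^3\to\mathbb X$ has norm at most $CL^d$. Let $\cI$ be the Duhamel operator of the linear part of \eqref{veq}. It maps $\mathbb X$ to $\mathbb Y$ and to $C(I;H^\sigma)$ with norm at most 1. If $\Pi$ is the projection to the modes $|s|\le R$, then
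\begin{equation}\label{high}
\|\cI(1-\Pi)\|_{\mathbb X\to\mathbb Y}\le CR^{-r_*}.
\end{equation}
Equation \eqref{veq} reads $v=z+i\rho\,\cI\cY(v,v,v)$, where $z=\cI(b\dot\beta)$.

\subsection{A priori bound}
Let $r_*>d/2$, and take $d/2<\sigma'<\min(r_*,\sigma)$. The nonlinearity conserves $\|v\|_0$. So by the It\^o formula all moments of $\|v\|_0$ are bounded uniformly in all the parameters. The contribution of the nonlinearity to $d\|v\|^2_\sigma/d\tau$ is at most
$$
C\rho L^d\|v\|^2_{\sigma'}\|v\|_\sigma^2\le C\rho L^d\|v\|_{\sigma+r_*}^{2\vartheta}\|v\|_0^{4-2\vartheta},\qquad\vartheta=\frac{\sigma+\sigma'}{\sigma+r_*}<1 .
$$
By Young's inequality the damping absorbs the factor with $\|v\|_{\sigma+r_*}$. Hence the solution is global, and the It\^o formula gives
\begin{equation}\label{apriori}
\EE\|v(\tau)\|_\sigma^4\le Z^{C_2}.
\end{equation}
Nowhere else do we need more than $r_*>0$.

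\subsection{The quasisolution and its linearisation}
The term $V_n=\rho^nv^{(n)}$ is a polynomial $V_n[z]$ of degree $2n+1$ in $z$. Theorem~\ref{t:diag} gives
\begin{equation}\label{Vn}
\EE\|V_n(\tau)\|_\sigma^2\le C(C\eps)^n,\qquad n\le N .
\end{equation}
Define real-linear operators $S_n:\mathbb X\to\mathbb Y$ by $S_nf=\partial_\xi V_n[z+\xi\,\cI f]\big|_{\xi=0}$. Then
$$
S_0=\cI,\qquad S_n=\cI\sum_{n_1+n_2+n_3=n-1}\cL(V_{n_1},V_{n_2})S_{n_3},
$$
where $\cL(V,V')y=i\rho\big(\cY(y,V,V')+\cY(V,y,V')+\cY(V,V',y)\big)$.

We estimate $S_n$ by perturbing the force. Let $b_1(s)=\lan s\ran^{-M}\chi_0(s/R)$, where $M=M(d,\sigma)$ is so large that the seminorms of $b_1^2$ needed in Theorem~\ref{t:diag} are bounded uniformly in $R\ge1$. Let $z_1=\cI(b_1\dot\beta')$, where $\beta'$ is an independent copy of $\beta$. The process $z+\xi z_1$ has the law of $z$ with $b^2$ replaced by $b^2+\xi^2b_1^2$. So $V_n[z+\xi z_1]$ satisfies \eqref{Vn} for $-1\le\xi\le1$. It is a polynomial of degree at most $2n+1$ in $\xi$. By Bernstein's inequality, its derivative at $\xi=0$ satisfies \eqref{Vn} with an extra factor $(2n+1)^2$.

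Take the expectation in $\beta'$ first. The last bound becomes
\begin{equation}\label{Hn}
\EE\,\mathcal H_n(\tau)^2\le C(2n+1)^2(C\eps)^n,
\end{equation}
where $\mathcal H_n(\tau)$ is the Hilbert--Schmidt norm of the operator $f\mapsto S_n(b_1f)(\tau)$ from the real space $L_2(I;\ell^2)$ to $H^\sigma$. Since $b_1^{-1}\le CR^M$ on the range of $\Pi$,
$$
\|S_n\Pi\|_{\mathbb X\to\mathbb Y}\le CR^ML^{d/2}\|\mathcal H_n\|_{L_6(I)} .
$$

For a Hilbert-valued polynomial of degree $k$ in Gaussian variables, the $L_6$-norm is at most $C^k$ times the $L_2$-norm \cite[Chapter~5]{Jan}. Apply this in \eqref{Vn} and \eqref{Hn}, take $\eps_r$ small, and use Chebyshev's inequality. For any $A\ge1$ we obtain an event $\mathcal G$ with $\mathbb P(\mathcal G^c)\le Z^{-A}$ on which
\begin{equation}\label{good}
\|V_n\|_{\mathbb Y}\le Z^{A}4^{-n},\qquad\|S_n\Pi\|_{\mathbb X\to\mathbb Y}\le R^MZ^{A+d}4^{-n}\qquad\forall\,n\le N .
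\end{equation}
Note that $\eps_r$ does not depend on $A$ or $R$.

\subsection{The remainder}
We work on $\mathcal G$. Constants in the exponents may now depend on $A$. Put $U=A^N=\sum_{n\le N}V_n$ and $\cL=\cL(U,U)$. By \eqref{good}, $\|\cL\|_{\mathbb Y\to\mathbb X}\le Z^{C}$ with $C$ independent of $R$. In view of \eqref{high} we can fix $R$, equal to a power of $Z$, such that $\|\cL\cI(1-\Pi)\|\le1/4$.

Let $\sum'$ denote the sum over $n_1,n_2,n_3\le N$ with $n_1+n_2+n_3\ge N$. The process $v=U+\cI f$ is a solution if
\begin{equation}\label{rem}
(1-\cL\cI)f=f_0+\mathcal Q(\cI f),\qquad f_0=i\rho{\sum}'\cY(V_{n_1},V_{n_2},V_{n_3}).
\end{equation}
Here $\mathcal Q:\mathbb Y\to\mathbb X$ collects the quadratic and the cubic terms, whose norms are at most $Z^C$. By \eqref{good}, $\|f_0\|_{\mathbb X}\le Z^C2^{-N}$.

Define an operator in $\mathbb X$ by
$$
\mathcal P=1+\sum_{n_1+n_2+n_3\le N-1}\cL(V_{n_1},V_{n_2})S_{n_3}\Pi .
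$$
Then $\|\mathcal P\|\le Z^C$ and $\cI\mathcal P=\cI(1-\Pi)+\sum_{n\le N}S_n\Pi$. Therefore
$$
(1-\cL\cI)\mathcal P=1-\cL\cI(1-\Pi)-{\sum}'\cL(V_{n_1},V_{n_2})S_{n_3}\Pi .
$$
The last sum has norm at most $Z^C2^{-N}\le1/4$. So $1-\cL\cI$ has a right inverse $\mathcal P'$ with $\|\mathcal P'\|\le Z^C$.

Substitute $f=\mathcal P'f'$ in \eqref{rem}. The map $f'\mapsto f_0+\mathcal Q(\cI\mathcal P'f')$ is a contraction of the ball of radius $2\|f_0\|_{\mathbb X}$. This gives a solution of \eqref{veq} in $C(I;H^\sigma)$. Solutions in this space are unique, by Gronwall's lemma. Thus on $\mathcal G$
\begin{equation}\label{close}
\sup_{\tau\in I}\|v(\tau)-U(\tau)\|_\sigma\le Z^C2^{-N}.
\end{equation}

\subsection{End of the proof}
We have $|v_s|\le L^{d/2}\lan s\ran^{-\sigma}\|v\|_\sigma$. By \eqref{Vn} and the moment inequality above, $\EE\|U(\tau)\|_\sigma^4\le C$. Choose $A$ large in terms of $d$ and $C_2$. On $\mathcal G$ use \eqref{close}. On $\mathcal G^c$ use \eqref{apriori} and the Cauchy inequality. We get
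$$
\big|\mathcal N_s(\tau)-\EE|U_s(\tau)|^2\big|\le Z^{-1}\lan s\ran^{-2\sigma},\qquad\tau\in I .
$$
Without \eqref{apriori} the same holds with $\EE\,\mathbf 1_{\mathcal G}|v_s|^2$ in place of $\mathcal N_s$.

Finally, by Theorem~\ref{t:diag} the terms of $\EE|U_s|^2$ with $k_1+k_2>N$ are at most $C2^{-N}\lan s\ran^{-r}$ in total. By \eqref{unif} the other terms give $\sum_{j\le N/2}\eps^jm^j$, with an error at most $C\nu^{1/100}\lan s\ran^{-r}$. This sum differs from $m$ by at most $C2^{-N}\lan s\ran^{-r}$. Theorem~C is proved. \qed

\begin{thebibliography}{99}

\bibitem{DH1} Y.~Deng, Z.~Hani, {\it Full derivation of the wave kinetic equation}, Invent. Math. {\bf 233} (2023), 543--724.

\bibitem{DH2} Y.~Deng, Z.~Hani, {\it Derivation of the wave kinetic equation: full range of scaling laws}, arXiv:2301.07063.

\bibitem{DH3} Y.~Deng, Z.~Hani, {\it Long time justification of wave turbulence theory}, arXiv:2311.10082.

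\bibitem{D} A.~Dymov, {\it Kinetic approximation for equations of discrete turbulence in the subcritical case}, arXiv:2505.16488.

\bibitem{DK1} A.~Dymov, S.~Kuksin, {\it Formal expansions in stochastic model for wave turbulence 1: kinetic limit}, Comm. Math. Phys. {\bf 382} (2021), 951--1014; arXiv:1907.04531.

\bibitem{DK2} A.~Dymov, S.~Kuksin, {\it Formal expansions in stochastic model for wave turbulence 2: method of diagram decomposition}, J. Stat. Phys. {\bf 190} (2023), 3; arXiv:1907.02279.

\bibitem{DKMV} A.~Dymov, S.~Kuksin, A.~Maiocchi, S.~Vl\u adu\c t, {\it The large-period limit for equations of discrete turbulence}, arXiv:2104.11967.

\bibitem{GH} R.~Grande, Z.~Hani, {\it Rigorous derivation of damped-driven wave turbulence theory}, Arch. Ration. Mech. Anal. {\bf 250} (2026), 27; arXiv:2407.10711.

\bibitem{Jan} S.~Janson, {\it Gaussian Hilbert Spaces}, Cambridge University Press, 1997.

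\bibitem{LS} J.~Lukkarinen, H.~Spohn, {\it Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. {\bf 183} (2011), 79--188.

\bibitem{NI} H.~Nagamochi, T.~Ibaraki, {\it Algorithmic Aspects of Graph Connectivity}, Cambridge University Press, 2008.

\bibitem{W} H.~W.~Wyld, {\it Formulation of the theory of turbulence in an incompressible fluid}, Ann. Physics {\bf 14} (1961), 143--165.

\bibitem{ZL} V.~Zakharov, V.~L'vov, {\it Statistical description of nonlinear wave fields}, Radiophys. Quantum Electron. {\bf 18} (1975), 1084--1097.

\end{thebibliography}

\end{document}
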